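\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\tG}{\tilde{\mathbf{G}}}

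\begin{document}

\title{Morita equivalence classes of $2$-blocks with solvable fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to basic Morita equivalence, the $2$-blocks whose fusion system is that of a solvable group. The defect groups may be nonabelian and of any rank. The class contains all controlled $2$-blocks and all $2$-blocks with abelian hyperfocal subgroup. Each such block is equivalent to a block of maximal defect of a group whose only nonabelian composition factors are $SL_2(2^n)$, $Sz(2^n)$, $PSU_3(2^n)$ and $J_1$. We give an application to Rouquier's conjecture.
\end{abstract}

\section{Introduction}

Let $(K,\cO,k)$ be a $2$-modular system with $k$ algebraically closed. Eaton and Livesey~\cite{el} list the Morita equivalence classes of blocks with abelian defect groups of rank at most four, starting from the description of the blocks of quasisimple groups in~\cite{ekks}. Further cases have been settled since. Zhang and Zhou~\cite{zz} show that a block is inertial if its defect group is abelian with no direct factor of order $2$, and Zhou and Zhang~\cite{zhz} treat abelian defect groups when the inertial quotient has prime order. Hu, Zhang and Zhou~\cite{hzz} prove Brou\'e's conjecture when the hyperfocal subgroup is a Klein four group. Among nonabelian defect groups, there are classifications for Suzuki $2$-groups~\cite{ea}, for quaternion groups~\cite{eekls}, and for controlled blocks with $2$-generated defect groups~\cite{ga}. A proof of Donovan's conjecture has been announced in~\cite{oa}. That is a finiteness statement, and we do not use it.

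In this paper we drop both the bound on the rank and the assumption that the defect group is abelian. Call a block \emph{solvable} if its fusion system is the $2$-fusion system of a finite solvable group. Controlled blocks are solvable, and so are blocks with abelian hyperfocal subgroup. Blocks with abelian defect groups belong to both classes.

There are two main difficulties. The first is that $2$-elements can now permute the components of a group and induce outer automorphisms on them. We therefore replace components by smaller groups one conjugacy class at a time, using equivalences that respect all automorphisms. The second is that the blocks of quasisimple groups which arise are no longer those of~\cite{ekks}, and have to be found.

Call a finite group $H$ \emph{standard} if
\begin{enumerate}[(S1)]
\item $O_{2'}(H)$ is cyclic and central;
\item each component of $H$ is a perfect central extension of $SL_2(2^n)$, $PSU_3(2^n)$ or $Sz(2^{2n-1})$ for some $n\geq 2$, or is $J_1$;
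\item $H/F^*(H)$ is solvable.
\end{enumerate}
A \emph{standard block} is a block of maximal defect of a standard group. A Morita equivalence is \emph{basic} if it is induced by a bimodule with endopermutation source.

\begin{theorem}\label{main}
Let $G$ be a finite group and let $B$ be a block of $\cO G$ with defect group $P$ and fusion system $\cF$. Then $B$ is solvable if and only if it is basic Morita equivalent to a standard block $C$ of a standard group $H$.

In this case $P$ may be identified with a Sylow $2$-subgroup of $H$ so that $\cF=\cF_P(H)$. The block $C$ is the only block of maximal defect over its character of $O_{2'}(H)$, and $[H:O_{2'}(H)]$ is bounded in terms of $|P|$.
\end{theorem}

Thus $C$ is specified by the group $H/O_{2'}(H)$, taken from a finite list depending on $P$, and a class in $H^2(H/O_{2'}(H),k^\times)$.

\begin{corollary}\label{hyp}
If the hyperfocal subgroup $Q$ of $B$ is abelian, then $H$ has a normal subgroup $Q_0\times S_1\times\cdots\times S_t$ with Sylow $2$-subgroup $Q$, where $Q_0\leq Q$ and each $S_i$ is $J_1$ or some $SL_2(2^n)$. If $P$ is abelian, of any rank, then $O_2(H)\times S_1\times\cdots\times S_t$ is normal of odd index in $H$.
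\end{corollary}

\begin{remark}
(i) For abelian $P$ of rank at most four, $S_1\times\cdots\times S_t$ is one of $1$, $A_5$, $A_5\times A_5$, $SL_2(8)$, $J_1$ and $SL_2(16)$. This gives the classes in~\cite[Theorem 1.1]{el}, and shows that the equivalences there may be chosen basic.

(ii) It is left open in~\cite{eekls} whether every block with quaternion defect groups is Morita equivalent to a principal block. The undecided blocks listed there have defect groups $Q_{16}$ and two simple modules. By Proposition~\ref{small} below, they are equivalent to the principal block of a double cover of $S_4$ or $S_5$. So the answer is affirmative.

(iii) We do not determine all coincidences between the Morita equivalence classes of standard blocks. The proof uses the classification of finite simple groups.
\end{remark}

Rouquier~\cite{ro} proposed an extension of Brou\'e's conjecture, by which a block with abelian hyperfocal subgroup $Q$ should be derived equivalent to its Brauer correspondent in $N_G(Q)$.

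\begin{corollary}\label{rouquier}
Suppose that the hyperfocal subgroup $Q$ of $B$ is abelian, and let $b$ be the Brauer correspondent of $B$ in $\cO N_G(Q)$.
\begin{enumerate}[(a)]
\item If $Q$ has no direct factor $(C_2)^2$, then $B$ and $b$ are basic Morita equivalent.
\item If $Q$ has no direct factor $(C_2)^4$, or if $Q\leq Z(P)$, then $B$ and $b$ are derived equivalent.
\end{enumerate}
\end{corollary}

This falls short of the full derived form of Rouquier's conjecture for the prime $2$. The missing ingredient is a tilting complex for $SL_2(2^n)$, with $n\geq4$ even, that is equivariant for all field automorphisms.

Section~\ref{background} contains background. Section~\ref{extensions} develops the method for replacing components. Quasisimple groups are treated in Sections~\ref{smallsection}, \ref{lie} and~\ref{others}. We prove Theorem~\ref{main} and Corollary~\ref{hyp} in Section~\ref{proof}, and Corollary~\ref{rouquier} in Section~\ref{derived}.

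\section{Notation and background}\label{background}

\subsection{Morita equivalence}

Basic Morita equivalences lift from $k$ to $\cO$ by~\cite[Theorem 1.13]{kl}, so we work over $k$ until Section~\ref{derived}. They are closed under composition and preserve defect groups and fusion systems, the identification being given by a vertex $\Delta P$ of the bimodule (see~\cite{pu99} and~\cite[9.11]{lin}).

We call a module \emph{basic} if all its indecomposable summands have endopermutation sources. Such modules are the summands of sums of modules induced from endopermutation modules. Hence the property is preserved by restriction, inflation, induction, tensor products and tensor induction. It may be checked on a subgroup of odd index.

Let $N\lhd G$ and $N'\lhd G'$, with an identification $G/N=G'/N'$. The \emph{diagonal group} is $\cD=\{(g,g'):gN=g'N'\}$. Let $b\in kN$ and $b'\in kN'$ be central idempotents stable under $G$ and $G'$ respectively, and let $X$ be a $k\cD$-module. By Marcus~\cite[Theorem 3.4]{ma}, the restriction of $X$ to $N\times N'$ induces a Morita equivalence between $kNb$ and $kN'b'$ if and only if $\Ind_{\cD}^{G\times G'}X$ induces one between $kGb$ and $kG'b'$.

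Write $\cT(B)$ for the group of self-equivalences of $B$ with trivial source. By~\cite[Theorem 1.1]{bkl} there is a homomorphism
\begin{equation}\label{pic}
\cT(B)\longrightarrow \Out(P,\cF)
\end{equation}
whose kernel embeds in $\Hom(E,k^\times)$, where $E$ is the inertial quotient.

\subsection{Blocks and normal subgroups}

Let $m(G)$ be the product of the orders of the nonabelian composition factors of $G$, counted with multiplicity. Then $m(H)\leq m(G)$ for every section $H$ of $G$.

Suppose that $B$ covers a block $b$ of $N\lhd G$. The Fong--Reynolds reduction replaces $G$ by the stabiliser of $b$. If $b$ is stable and nilpotent, then by K\"ulshammer and Puig~\cite{kp}, $B$ is basic Morita equivalent to a block of a group $G'$ with $m(G')=m(G/N)$. Repeating these steps, which do not increase $m$, one reaches a \emph{reduced} block~\cite[Proposition 6.1]{ae}. This means that $B$ is quasiprimitive, and that any $N\lhd G$ with a nilpotent block covered by $B$ lies in $O_2(G)Z(G)$. We include the requirement that $O_{2'}(G)$ is cyclic and acts faithfully on $B$.

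\subsection{Solvable fusion systems}

We use the following facts about a saturated fusion system $\cF$ on a $2$-group $P$; see~\cite[II.12]{ako}, where our solvable systems are called Puig-solvable.
\begin{itemize}
\item $\cF$ is solvable if and only if $O^2(\cF)$ is, and if and only if $O^{2'}(\cF)$ is. If $Z$ is central in $\cF$, then $\cF$ is solvable if and only if $\cF/Z$ is.
\item Saturated subsystems of a solvable system are solvable.
\item If $\cF$ is solvable, then each $\Aut_\cF(R)$ is solvable. If also $P\neq1$, then $\cF$ has a nontrivial elementary abelian normal subgroup.
\end{itemize}
By Goldschmidt's theorem~\cite{go}, a nonabelian simple group with a nontrivial strongly closed abelian $2$-subgroup is a group from (S2), a Ree group ${}^2G_2(q)$, or $PSL_2(q)$ with $q\equiv\pm3\pmod 8$. So no other simple group has a solvable principal block.

\begin{lemma}\label{updown}
Let $B$ cover a block $b$ of $N\lhd G$, where $G/N$ is solvable. Then $B$ is solvable if and only if $b$ is.
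\end{lemma}

\begin{proof}
We may assume that $[G:N]$ is a prime $r$ and that $b$ is $G$-stable. Let $\cF^+$ be the fusion system of $b$ as a primitive idempotent of $(kN)^G$. It is defined on a defect group of $B$. By~\cite[Theorem 3.5]{ks} it contains $\cF_B$, and it contains $\cF_b$ as a weakly normal subsystem.

If $r=2$, then $\cF_B=\cF^+$, and $\cF_b$ has $2$-power index in it.

If $r$ is odd, then $\cF_b$ has odd index in $\cF^+$. Let $(R,f)$ be a $b$-subpair. The linear characters of $G/N$ permute the blocks of $C_G(R)$ covering $f$ transitively, and this action commutes with that of $N_G(R,f)$. So $N_G(R,f)$ acts on these blocks through a group of odd order. Hence $\cF_B$ also has odd index in $\cF^+$, and $O^{2'}(\cF_B)=O^{2'}(\cF_b)$.
\end{proof}

\section{Extensions of blocks}\label{extensions}

From now on the letter $K$ denotes a finite group. Let $K\lhd A$, put $C=C_A(K)$, and let $b$ be an $A$-stable central idempotent of $kK$. A \emph{model} for $(A,K,b)$ consists of:
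\begin{enumerate}[(M1)]
\item groups $K'\lhd A'$ with $A'/K'=A/K$, and an $A'$-stable central idempotent $b'$ of $kK'$;
\item a basic module $X$ for the diagonal group $\cD$, inducing a Morita equivalence between $kKb$ and $kK'b'$;
\item a homomorphism $\iota:C\to A'$ whose graph $C^\flat$ is a normal subgroup of $\cD$ acting trivially on $X$.
\end{enumerate}
We view $A/C$ as a subgroup of $\Aut(K)$. The next result combines the wreath product construction of~\cite{ma} with the idea of Sp\"ath's butterfly theorem~\cite{sp}.

\begin{proposition}\label{replace}
Suppose that $(A,K,b)$ has a model with $m(K')<m(K)$. Let $G$ have a normal subgroup $N=K^t/Y$, where $Y\leq Z(K)^t$. Suppose that conjugation on $N$ is induced by a homomorphism $\rho:G\to(A/C)\wr S_t$ extending the natural map on $N$. Then each block of $G$ lying over the image of $b^{\otimes t}$ is basic Morita equivalent to a block of a group $G'$ with $m(G')<m(G)$.
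\end{proposition}

\begin{proof}
Replace $A,A',K,K',C,X$ by $A\wr S_t$, $A'\wr S_t$, $K^t$, $K'^t$, $C^t$, $X^{\otimes t}$. The new module is tensor induced, so is basic. Then shrink $A$ to the preimage of $\rho(G)$, and shrink $A'$ correspondingly.

Now $Y\lhd A$, and $\iota(Y)$ is normal in $A'$ and central in $K'$. Factor out $Y$ and $\iota(Y)$, and replace $X$ by its coinvariants. This is still a Morita bimodule, because $yx=x\iota(y)$ for $y\in Y$ and $x\in X$. It is still basic: as $X$ is projective over $K$, a vertex meets $Y\times\iota(Y)$ inside $C^\flat$, which acts trivially on the source.

So we may assume that $N=K$ and that $\rho:G\to A/C$ is surjective. Let $T$ be the fibre product of $G$ and $\cD/C^\flat$ over $A/C$. It has normal subgroups
\[
\{(x,(x,1)C^\flat):x\in K\}\cong K,\qquad \{(1,(1,x')C^\flat):x'\in K'\}\cong K',
\]
which intersect trivially, and $T/K'\cong G$. Put $G'=T/K$. Then $K'\lhd G'$, $G'/K'=G/K$, and $T$ is the diagonal group of $G$ and $G'$. Regard $X$ as a basic $kT$-module through $T\to\cD/C^\flat$, and apply Marcus' theorem.
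\end{proof}

The following lemma will be used to construct models.

\begin{lemma}\label{glue}
Assume \textup{(M1)}. Let $K\times K'\leq\cD_0\lhd\cD$ with $4\nmid[\cD:\cD_0]$, and let $\cD_1/\cD_0$ be a Sylow $2$-subgroup of $\cD/\cD_0$. Let $X_1$ be a basic $k\cD_1$-module inducing a Morita equivalence between $kKb$ and $kK'b'$. Suppose that its restriction $X_0$ to $\cD_0$ is indecomposable and $\cD$-stable.

Then $X_0$ extends to a basic $k\cD$-module, after $A'$ has been replaced by a central extension with cyclic kernel of odd order, pulled back from $\cD/\cD_0$, and $K'$ by its preimage.
\end{lemma}

\begin{proof}
Write $\bar\cD=\cD/\cD_0$ and $\bar\cD_1=\cD_1/\cD_0$. The algebra $\End_{k\cD_0}(X_0)$ is local and embeds in $Z(kK'b')$. Its unit group is therefore $k^\times\times U$, with $U$ abelian of $2$-power exponent.

The obstruction to extending $X_0$ lies in $H^2(\bar\cD,k^\times)\times H^2(\bar\cD,U)$. Its second component vanishes, since it vanishes on $\bar\cD_1$. Its first component is killed by a central extension as in the statement. So some extension $X$ exists. If $\bar\cD_1=1$, then $X$ is basic.

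Suppose that $|\bar\cD_1|=2$. Taking $X$ as base point, the extensions of $X_0$ to $\cD_1$ are classified by $H^1(\bar\cD_1,U)$, a group of exponent at most $2$. Let $\Sigma$ be the nonempty set of classes of basic extensions. If $X_1,X_2,X_3$ are basic extensions, then so is $X_1\otimes_{kK'}X_2^*\otimes_{kK}X_3$, because it induces a composite of basic Morita equivalences. Its class is $[X_1]-[X_2]+[X_3]$. Hence a sum of an odd number of elements of $\Sigma$ lies in $\Sigma$.

The normaliser of $\bar\cD_1$ acts on $\Sigma$ through a group of odd order, so the sum of an orbit is a fixed element of $\Sigma$. Since $|\bar\cD_1|=2$, this element is stable, and so is the restriction of a class in $H^1(\bar\cD,U)$. Twisting $X$ by that class gives an extension which is basic on $\cD_1$, and hence basic.
\end{proof}

Our last tool adjoins diagonal automorphisms of odd order to a group without changing its blocks. It is a form of duality for crossed products; compare~\cite[Remark 4.4]{pu11}.

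Let $K_0\lhd K_1$, with $I=K_1/K_0$ abelian of odd order. Let $\mu$ be the group of $|I|$-th roots of unity in $k$. Let $\Lambda$ be the group of functions $\zeta\chi:I\to\mu$, where $\zeta\in\mu$ and $\chi\in\Hom(I,\mu)$. The group $K_1$ acts on $\Lambda$ by translation, and $\mu\times K_1\lhd\Lambda\rtimes K_1$.

\begin{lemma}\label{enlarge}
Let $E=K_0^t/Y\lhd G$, where $Y\leq Z(K_1)^t$. Suppose that conjugation on $E$ comes from an action of $G$ on $K_1^t$ that permutes the factors and preserves $K_0^t$, and in which $E$ acts by conjugation. Let $B$ be a block of $G$ covering a block $b_E$ of $E$.

Then $B$ is source algebra equivalent to a block $B^\sharp$ of a group $G^\sharp$ with $m(G^\sharp)=m(G)$ and with a normal subgroup $(\mu\times K_1)^t/Y$. The action of $G^\sharp$ on this subgroup is generated by those of $\Lambda^t$, $K_1^t$ and $G$. The block $B^\sharp$ covers $b_E$ and lies over the natural character of each copy of $\mu$.
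\end{lemma}

\begin{proof}
Let $G^+$ be the quotient of $(K_1^t/Y)\rtimes G$ that identifies the two copies of $E$. Then $G^+/E=I^t\rtimes G/E$ acts on $\Lambda^t$, and we put $G^\sharp=\Lambda^t\rtimes G^+$.

The linear character $\nu:(\lambda_i)\mapsto\prod_i\lambda_i(1)$ of $\Lambda^t$ has stabiliser $\Lambda^t\rtimes G$, and $k[\Lambda^t\rtimes G]e_\nu\cong kG$. Take $B^\sharp$ to be the Fong--Reynolds correspondent of $B$.
\end{proof}

Call a block $b$ of a quasisimple group $L$ \emph{removable} if the following holds. Whenever $L$ is a component of a group $G$ and $B$ is a quasiprimitive block of $G$ lying over $b$, the block $B$ is basic Morita equivalent to a block of a group $G'$ with $m(G')<m(G)$.

Apply Proposition~\ref{replace} to the product of the conjugates of $L$. It shows that $b$ is removable if $(A,L,b)$ has a model with $m(K')<m(L)$, for some $A$ inducing all of $\Aut(L)_b$. The same holds with $L$ replaced by a perfect central extension to which these automorphisms lift.

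\section{Blocks with small defect groups}\label{smallsection}

The argument below extends Linckelmann's for Klein four defect groups~\cite{li94}. We use the theorem of~\cite{cekl} that the simple module of a nilpotent block with Klein four defect groups has trivial source.

\begin{proposition}\label{small}
Let $Z\leq Z(G)$ be a $2$-group. Let $B$ be a solvable, non-nilpotent block of $kG$ with defect group $P$ such that $P/Z$ is $C_2\times C_2$ or $D_8$. Then there is a central extension $\Gamma$ of $A_4$, $A_5$, $S_4$ or $S_5$ by $Z$, with Sylow $2$-subgroup $P$, such that $B$ is basic Morita equivalent to $B_0(k\Gamma)$. The bimodule may be chosen with vertex $\Delta P$ and with $\Delta Z$ acting trivially.
\end{proposition}

\begin{proof}
Bars denote passage to the quotient by $Z$. The system $\cF/Z$ is that of $A_4$ or $S_4$. Let $Q$ be the preimage of its normal four group, and let $(R,e_R)$, for $R\leq P$, be the subpairs below a maximal one.

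Put $N=N_G(Q,e_Q)$. By~\cite{kp}, the block $kNe_Q$ has source algebra $jkNj\cong k\Gamma_0$, where $\cF=\cF_P(\Gamma_0)$ and $\bar\Gamma_0$ is $A_4$ or $S_4$. No cocycle or endopermutation module intervenes, since $\Gamma_0/Q$ is $C_3$ or $S_3$ and $[P:Q]\leq 2$.

Let $Y=kGf$ be the summand of the $kG$-$k\Gamma_0$-bimodule $kGj$ that is the Green correspondent of $kNj$. It has vertex $\Delta P$ and is a summand of $kGi\otimes_{kP}k\Gamma_0$, for a source idempotent $i$ of $B$. The algebra $A=fkGf$ is Morita equivalent to $B$, and $A=k\Gamma_0\oplus U$ as a $k\Gamma_0$-bimodule. As $\cF=\cF_P(\Gamma_0)$, the summands of $U$ have vertices conjugate to subgroups of $\Delta P$.

\emph{Step 1: the Brauer quotient $A(R)$ equals $kC_{\Gamma_0}(R)$ whenever $Z<R\leq P$.} If $R\geq Q$, this follows from $C_G(R)\leq N$. Otherwise $P_1=N_{\Gamma_0}(R)$ is a $2$-group properly containing $R$, and we may assume that $P_1\leq P$.

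By descending induction, $A(R_1)$ is local for $R<R_1\leq P_1$. Let $i_1$ be a primitive idempotent of $A(R)^{P_1}$ with $\Br_{P_1}(i_1)\neq0$. Then $\Br_R(f)-i_1$ is killed by every $\Br_{R_1}$, and so lies in
\[
\Tr_R^{P_1}(A(R))=\Br_R(\Tr_R^{\Gamma_0}(A^R)).
\]
This ideal is nilpotent, because $Y$ is indecomposable with vertex $\Delta P$. So $\Br_R(f)=i_1$ is a source idempotent of the nilpotent block $e_R$ of $C_G(R)P_1$, which has defect group $P_1$.

The simple module of this block is inflated from a block with defect group $P_1/R$, of order $2$ or a Klein four group. It therefore has trivial source, and the source algebra is $kP_1$. That algebra is a crossed product of $A(R)$ with $P_1/C_P(R)$, so $\dim A(R)=|C_P(R)|$, as required.

\emph{Step 2: restriction from $\bar A$ to $k\bar\Gamma_0$ is a stable equivalence.} By Step 1, $\bar U$ is a projective bimodule. The multiplication map $\bar A\otimes_{k\bar\Gamma_0}\bar A\to\bar A$ splits, since $\bar A$ is separable relative to $k\bar P$. Its kernel is projective as a $k\bar\Gamma_0$-bimodule, and so as an $\bar A$-bimodule.

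Suppose that $\bar\Gamma_0=S_4$. The hyperfocal subalgebra~\cite{pu00} grades $iBi$ by $P/Q$. By Green's indecomposability theorem the summands of $iBi\otimes_{kP}k\Gamma_0$ are graded, so $\bar A$ is graded compatibly with $kS_4$. Taking identity components above shows that restriction from $\bar A_1$ to $kA_4$ is also a stable equivalence. If $\bar\Gamma_0=A_4$, put $\bar A_1=\bar A$.

\emph{Step 3: the simple modules.} By Step 2 there is a simple $\bar A$-module $S$ of odd dimension. It stays simple over $\bar A_1$. So, up to projective summands, its restriction to $A_4$ is indecomposable of odd dimension. It is therefore a Heller translate of a one-dimensional module, and is endotrivial.

If $\bar\Gamma_0=S_4$, write $S\otimes S^*=k\oplus S'$. Then $S'$ is free over $\bar Q$, and
\[
\hat H^0(S_3,S'^{\bar Q})=\hat H^0(S_4,S')=0,
\]
because the stable endomorphism ring of $S$ is $k$. Hence $S'^{\bar Q}$ is projective over $S_3$, and $S'$ is projective. So $S$ is an endotrivial $k\bar\Gamma_0$-module in both cases.

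Follow the stable equivalence by $S^*\otimes-$, so that $S$ is sent to $k$. The other simple $\bar A_1$-modules are then sent to non-projective indecomposable $kA_4$-modules with no stable maps to or from $k$ or each other. Such a module has Loewy length at most two, and $k$ occurs in neither its top nor its socle. So it is one of the nontrivial simple modules $\omega,\omega^2$, or one of the two uniserial modules with composition factors $\omega,\omega^2$. The two kinds cannot both occur. The uniserial modules are the restrictions of the two-dimensional simple $kA_5$-modules.

None of these four modules is stable under $S_4$. So if $\bar\Gamma_0=S_4$, any other simple $\bar A$-module is induced from $\bar A_1$. It is sent to the two-dimensional simple $kS_4$-module, or to the restriction of the four-dimensional simple $B_0(kS_5)$-module.

\emph{Step 4: conclusion.} If the first kind occurs, put $\Gamma=\Gamma_0$. Otherwise let $\Gamma$ be the central extension of $A_5$ or $S_5$ that restricts to $\Gamma_0$. It exists because $\bar\Gamma_0$ controls $2$-fusion in $\bar\Gamma$. Restriction is a stable equivalence from $B_0(k\bar\Gamma)$ to $k\bar\Gamma_0$. Put
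\[
M=Y\otimes_{k\Gamma_0}\Ind_{\Delta\Gamma_0}^{\Gamma_0\times\Gamma_0}(S)\otimes_{k\Gamma_0}B_0(k\Gamma).
\]
This module is basic, relatively $\Delta P$-projective and free over $kZ$, and $\Delta Z$ acts trivially on it.

The stable equivalence induced by $\bar M$ sends the simple $\bar B$-modules to simple modules. By~\cite[Theorem 4.14.10]{lin}, $\bar M$ is the sum of a Morita bimodule and a projective bimodule. The latter lifts to a projective summand of $M$ as a module for $(G\times\Gamma)/\Delta Z$. A complement is free over $kZ$ and is a Morita bimodule modulo $Z$. By Nakayama's lemma it is a Morita bimodule.
\end{proof}

\begin{corollary}\label{smallremovable}
Let $b$ be a solvable, non-nilpotent block of a quasisimple group $L$ with $L/Z(L)\not\cong A_5$. Put $Z=O_2(Z(L))$, and let $P$ be a defect group. Then $b$ is removable in each of the following cases.
\begin{enumerate}[(i)]
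\item $P/Z$ is $C_2\times C_2$ or $D_8$, and $\Out(L)_b=1$.
\item $P/Z\cong C_2\times C_2$ and $Z(L)$ has order at most $2$. Moreover there is a group $A=L.2\rtimes C_f$, with $f$ odd and $C_A(L)=Z$, inducing $\Aut(L)_b$, such that $b$ has defect groups $D_8$ as a block of $L.2/Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), Proposition~\ref{small} gives a model with $A=L$ and $A'=K'=\Gamma\times O_{2'}(Z(L))$.

In (ii), apply Proposition~\ref{small} to $L.2$ to get $\Gamma$ and a bimodule $M$. Let $\hat P$ be a Sylow $2$-subgroup of $\Gamma$. A generator of $C_f$ gives a basic self-equivalence of $B_0(k\Gamma)$ of odd order. There are two simple modules, so it fixes the trivial module, and hence has trivial source. The inertial quotient is trivial and $\Aut(\hat P)$ is a $2$-group. So this self-equivalence is trivial by~(\ref{pic}), and $M$ is $C_f$-stable.

Let $K'$ be the preimage of $A_4$ or $A_5$ in $\Gamma$, and put $A'=\Gamma\times C_f$. By Green's theorem, $M$ is induced from a module for the diagonal group of $L.2$ and $\Gamma$. There are at most two such modules, so each is $C_f$-stable. Lemma~\ref{glue} now gives a model.
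\end{proof}

\section{Groups of Lie type in odd characteristic}\label{lie}

In this section all reductive groups are in odd characteristic, and $F$ is a Frobenius endomorphism defining an $\mathbb F_q$-structure. For a semisimple element $s$ of odd order in the dual group, $e_s$ denotes the sum of the blocks meeting the Lusztig series of $s$.

\subsection{The Bonnaf\'e--Rouquier equivalence}

Let $\bH$ be reductive with $[\bH:\bH^\circ]\leq2$. Let $\bM\bU$ be a parabolic subgroup with $F$-stable Levi complement $\bM$ and with $\bH^F=\bH^{\circ F}\bM^F$. Suppose that $C_{\bH^{\circ*}}(s)\leq\bM^{\circ*}$ and that $e=e_s^{\bM^\circ}$ is $\bM^F$-stable. Let $\mathbf Y$ be the Deligne--Lusztig variety of $\bU$. By~\cite{br}, $H_c^*(\mathbf Y,k)e$ is concentrated in the degree $d=\dim\mathbf Y$ and induces a Morita equivalence between $k\bH^Fe_s$ and $k\bM^Fe$.

\begin{proposition}\label{BR}
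The module $X=H^d_c(\mathbf Y,k)e$ is basic, and its summands have vertices in $\Delta\bM^F$.
\end{proposition}

\begin{proof}
We use three results of~\cite{bdr}, all proved there for possibly disconnected groups.
\begin{itemize}
\item $X$ is the cohomology of a bounded complex $\mathcal C$ of $2$-permutation modules with vertices in $\Delta\bM^F$.
\item For a $2$-subgroup $R\leq\bM^F$, the Brauer quotient $\mathcal C(\Delta R)$ is the analogous complex for the variety $\mathbf Y_R$ of $C_\bU(R)$ in $C_\bH(R)$, cut by $\Br_R(e)$ (\cite[Section 3]{bdr}).
\item $\Br_R(e)$ is a sum of idempotents of rational series that are regular for $C^\circ_\bM(R)\leq C^\circ_\bH(R)$ (\cite[Proposition 4.11, Theorem 4.14]{bdr}).
\end{itemize}
By~\cite[Theorem 11.7]{br}, the cohomology of $\mathcal C(\Delta R)$ is therefore concentrated in the degree $\dim\mathbf Y_R$.

So every Brauer quotient of $\mathcal C\otimes_k\mathcal C^*$ has its cohomology in degree $0$. By a theorem of Bouc~\cite{bo}, this complex is homotopy equivalent to a summand of its term of degree $0$. Hence $X\otimes_kX^*$ is a $2$-permutation module with vertices in $\Delta\bM^F$. The result follows, as $X$ is a summand of $X\otimes X^*\otimes X$.
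\end{proof}

The last paragraph is the local criterion for Rickard's endosplit resolutions; see~\cite{ri,mi}.

\subsection{Solvable blocks}

Let $\bG$ be simple and simply connected. Let $\bT_0$ be the maximal torus of an $F$-stable pinning, and use the regular embedding $\tG=(\bG\times\bT_0)/Z(\bG)$. Write $\tilde G=\tG^F$.

If a reductive group has connected centre and only components of types $A$--$D$, then its isolated elements of odd order are central. The corresponding idempotent $e_s$ is a single block, namely the principal block twisted by a linear character (see~\cite[Theorem 21.14]{ce} and~\cite{en}).

\begin{lemma}\label{quaternion}
Let $\bM$ be connected reductive, and let $K\cong SL_2(q')$ be the normal subgroup of $\bM^F$ given by an $F$-orbit of components. Let $c$ be a block of $\bM^F$ covering $B_0(kK)$, with defect group $P$. Let $R\leq P$ be strongly closed in the fusion system of $c$. If the involution of $K$ is not a square in $R$, then $R$ centralises $K$.
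\end{lemma}

\begin{proof}
The group $Q=P\cap K$ is a quaternion Sylow subgroup of $K$, and $[R,Q]\leq R\cap Q\leq Z(K)$. So the image of any $r\in R$ in $PGL_2(q')$ centralises $Q/Z(K)$, and hence lies in it. Write $r=xy$ with $x\in Q$ and $y\in C_P(K)$.

Suppose that $x\notin Z(K)$. Then $x$ has order $4$. The central product $KC_{\bM^F}(K)$ has index at most $2$ in $\bM^F$. So $r$ is fused to $x'y$ for every $x'\in Q$ of order $4$. Choosing $x'$ with $\langle x,x'\rangle\cong Q_8$, we get an element $x'x^{-1}\in R\cap Q$ of order $4$. This is a contradiction.
\end{proof}

\begin{proposition}\label{isolated}
Let $\tilde b$ be a solvable block of $\tilde G$ with noncentral defect groups, in the series of an isolated element $s$. Then $q\equiv\pm3\pmod8$, the group $\bG$ has type $A_1$ or $E_7$, and $s$ is central. The corresponding block of $\bG^F_{\rm ad}$ has defect groups $D_8$.
\end{proposition}

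\begin{proof}
If $\tilde b$ covers the principal block of $\bG^F$, then the result follows from Lemma~\ref{updown} and Goldschmidt's theorem. So we may assume that $\bG$ is of exceptional type.

For $s$ noncentral, the centraliser has type
\[
A_2\subset G_2,\quad A_2^2\subset F_4,\quad A_2^3\subset E_6,\quad A_5A_2\subset E_7,\quad A_8,\ E_6A_2,\ A_4^2\subset E_8.
\]
By Enguehard~\cite{en} and Kessar--Malle~\cite{km}, $\tilde b$ is one of the following, up to a twist by a linear character.
\begin{enumerate}[(a)]
\item A block with $s$ noncentral that is not as in (c). There is one for each $s$.
\item One of two unipotent blocks of $E_7$, labelled by the cuspidal characters $E_6^\pm[\theta^{\pm1}]$. In the adjoint group the defect groups are dihedral of order $(q^2-1)_2$.
\item A block of $E_8$ labelled by $E_6^\epsilon[\theta^{\pm1}]$, where $s=1$ or the centraliser has type $E_6^\epsilon A_2^\epsilon$. In $\bG^F$ the defect groups have $2$-rank at most $4$.
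\end{enumerate}

In case (b) the two unipotent characters of the block have distinct degrees with equal $2$-parts, so the block is not nilpotent. A solvable fusion system on a dihedral group of order at least $16$ is nilpotent. Hence $(q^2-1)_2=8$, as claimed.

It remains to exclude (a) and (c). Let $P$ be a defect group, $\cF$ the fusion system and $Z=O_2(Z(\tilde G))$. Let $R/Z$ be a nontrivial elementary abelian normal subgroup of $\cF/Z$. We first find a $\tilde b$-subpair $(U,e)$ and a set of roots $\Phi_s$ such that
\begin{equation}\label{centric}
C_{P/Z}(U/Z)=U/Z,\qquad\text{and only elements of $Z$ in $U$ are killed by all of $\Phi_s$.}
\end{equation}

In case (a), choose a pair $(\bT,\vartheta)$ in the series of $s$, and let $\Phi_s$ be the set of roots whose coroots are orthogonal to $\vartheta$. We may choose $\bT$ so that, on each $F$-orbit of $n$ components of $\Phi_s$, the map $F^n$ acts as the scalar $\pm q^n$. Let $U=O_2(\bT^F)$.

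The roots in $\Phi_s$ span a sublattice of odd index in the root lattice, which gives the second part of~(\ref{centric}). For $\alpha\in\Phi_s$, let $z_\alpha\in U$ be the product of the elements $\beta^\vee(-1)$, over the pairs $\pm\beta$ in the $F$-orbit of $\pm\alpha$. Every component of $\Phi_s$ has type $A_l$ with $l\geq2$, or $E_6$. It follows that each $z_\alpha$ is an involution outside $Z$, that no root in $\Phi_s$ is trivial on $U$, and that the stabiliser $W(\Phi_s)^F$ of $\vartheta$ acts faithfully on $U/Z$.

So $\vartheta$ is in general position in $C^\circ_{\tG}(U)$, and determines a block of $C^\circ_{\tG}(U)^F$ with defect group $U$. This is covered by a unique block $e$ of $C_{\tilde G}(U)$, also with defect group $U$, and $N_{\tilde G}(U,e)$ induces $W(\Phi_s)^F$ on $U$. This gives the first part of~(\ref{centric}). By~\cite[Theorem 4.14]{bdr}, $(U,e)$ belongs to a block in $e_s$. That block is $\tilde b$, since for type $E_6A_2$ the group $U\cap\bG$ has rank $8$.

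In case (c) we may take $\tG=\bG$ and $Z=1$. If $s=1$, choose $\epsilon$ with $q\equiv\epsilon\pmod4$. Let $\bL$ be the Levi subgroup of type $E_6^\epsilon$ with $Z(\bL)^F\cong(C_{q-\epsilon})^2$. Let $U=O_2(Z(\bL)^F)$, and let $\Phi_s$ be the system $A_2$ orthogonal to $E_6$. Then $C_\bG^\circ(U)=\bL$.

The block $\tilde b$ contains the constituents of $R_\bL^\bG(\lambda)$, for a character $\lambda$ of central defect labelled by $E_6^\epsilon[\theta^{\pm1}]$. By the Curtis type formula and Brauer's second main theorem (see~\cite[Chapter 21]{ce}), the block $e$ of $C_{\bG^F}(U)$ over $\lambda$ gives a $\tilde b$-subpair. The relative Weyl group of $(\bL,\lambda)$ is $W(G_2)$ if $s=1$, when $U$ has exponent at least $4$, and is $S_3$ otherwise. It acts faithfully on $U$, so~(\ref{centric}) holds. Put $z_\alpha=\alpha^\vee(-1)$.

In both cases $R/Z$ meets the centre of $P/Z$. By~(\ref{centric}) there are $r\in R\cap U$ and $\alpha\in\Phi_s$ with $\alpha(r)=-1$. Put $z=z_\alpha$ and $\bC=C_{\tG}(z)$, a connected group. Let $(\langle z\rangle,e_z)\leq(U,e)$. After conjugation we may assume that $e_z$ has fusion system $C_\cF(z)$. In that system $C_R(z)$ is strongly closed, and its squares lie in $Z$.

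Suppose that $\pm\alpha$ is $F$-stable and that $\alpha$ is not a short root of $F_4$. Then the root subgroup $SL_2$ of $\alpha$ is a component of $\bC$. The semisimple label of $e_z$ is trivial on it, so $e_z$ covers the principal block of $SL_2(q)$. But $r$ does not centralise this group, contrary to Lemma~\ref{quaternion}.

Otherwise we are in case (a), and either $\bG$ has type $F_4$ or $E_6$, or $\bC$ has type $D_8$. So all components of $\bC$ are classical. By Proposition~\ref{BR}, $C_\cF(z)$ is the fusion system of $\bM^F$, where $\bM$ is the Levi subgroup of $\bC$ with roots $\{\beta\in\Phi_s:\beta(z)=1\}$. This system is solvable, so each $F$-orbit of components of $\bM$ gives a group $SL_2(q')$, with centre some $\langle z_\beta\rangle$. By Lemma~\ref{quaternion}, $C_R(z)$ is central in $\bM^F$. On the other hand, the product of the reflections in the orbit of $\pm\alpha$ fixes $z$ and $(U,e)$ and sends $r$ to $rz$. This is a contradiction.
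\end{proof}

\begin{corollary}\label{trichotomy}
Let $\tilde b$ be a solvable block of $\tilde G$ in the series of $s$. Let $\bM\leq\tG$ be an $F$-stable Levi subgroup dual to the smallest Levi subgroup containing $C_{\tG^*}(s)$. If $\tilde b$ is not nilpotent, then $q\equiv\pm3\pmod8$ and $\bM$ is not a torus.
\end{corollary}

\begin{proof}
Let $c$ be the block of $\bM^F$ corresponding to $\tilde b$. By Proposition~\ref{BR} it has the same fusion system. The group $[\bM,\bM]^F$ is a direct product of simply connected groups over extensions of $\mathbb F_q$. The blocks of the factors covered by $c$ are isolated, and are solvable by Lemma~\ref{updown}.

Suppose that all of them have central defect groups. The focal subgroup of $c$ lies in $[\bM,\bM]^F$, so it is central in $\bM^F$, and $c$ is nilpotent. Hence some factor has a block with noncentral defect groups. Proposition~\ref{isolated} gives $q^n\equiv\pm3\pmod8$ for some $n$, and the result follows.
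\end{proof}

\subsection{Removing the components}

\begin{proposition}\label{lieremovable}
Let $L$ be a quasisimple quotient of $\bG^F$ with $L/Z(L)\not\cong A_5$. Then every solvable block $b$ of $L$ is removable.
\end{proposition}

\begin{proof}
Put $K_0=\bG^F$ and regard $b$ as a block of $K_0$. Let $\tilde b$ be a block of $\tilde G$ covering $b$. It is solvable by Lemma~\ref{updown}. Let $s$ and $\bM$ be as in Corollary~\ref{trichotomy}.

Suppose first that $\tilde b$ is not nilpotent and $\bM=\tG$. Then Proposition~\ref{isolated} applies, and $q=p^f$ with $f$ odd. Corollary~\ref{smallremovable}(ii) holds for $K_0$, with $K_0.2=\{g\in\bG:g^{-1}F(g)\in Z(\bG)\}$ and with $C_f$ generated by the square of the standard Frobenius map $F_p$. The resulting model for $K_0$ shows that $b$ is removable. We exclude this case from now on.

Let $I=K_1/K_0$ be the odd part of $\tilde G/K_0$, and define $\mu$ and $\Lambda$ as in Section~\ref{extensions}. The group $\Theta$ of graph and field automorphisms acts on $\tilde G$, and $\Aut(K_0)=(\tilde G\rtimes\Theta)/Z(\tilde G)$ by~\cite[2.5]{gls}. Let $\tilde G$ act on $\Lambda$ through its projection to $I$, and put
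\[
\cW=\Lambda\rtimes(\tilde G\rtimes\Theta),\qquad K=\mu\times K_1,\qquad\tilde K=\mu\times\tilde G.
\]
Then $K$ and $\tilde K$ are normal in $\cW$, and $C=C_\cW(K)=Z(\tilde K)$. Regard $\tilde b$ as a block of $\tilde K$ over the natural character of $\mu$. Its idempotent lies in $kK$, because $\tilde K/K$ is a $2$-group. The blocks of $\tilde K$ that cover $b$ and lie over this character are conjugate under $\Lambda$.

Let $L$ be a component of $G$, and let $B$ be a quasiprimitive block of $G$ over $b$. Apply Lemma~\ref{enlarge} to the product of the conjugates of $L$. We obtain a group $G^\sharp$ with a normal subgroup $N=K^t/Y$, on which it acts through $(\cW/C)\wr S_t$. Adjusting the identification of the factors by $\cW^t$, we may assume that $B^\sharp$ lies over $\tilde b^{\otimes t}$.

If $\tilde b$ is nilpotent, then so are the blocks of $N$ covered by $B^\sharp$. The Fong--Reynolds and K\"ulshammer--Puig reductions then decrease $m$.

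Otherwise let $A$ be the stabiliser of $\tilde b$ in $\cW$. After a Fong--Reynolds reduction, $G^\sharp$ acts through $(A/C)\wr S_t$. By Proposition~\ref{replace}, it is enough to find a model for $(A,K,\tilde b)$ with $m(K')<m(K)$.

Let $c$ be the block of $\mu\times\bM^F$ corresponding to $\tilde b$. Let $A'$ be the stabiliser of $(\bM,c)$ in $A$, and put $K'=K\cap A'$. The block $\tilde b$ determines this pair up to $\tilde G$-conjugacy, and $C_{\tG^*}(s)\leq\bM^*$. So $A=KA'$ and $\tilde K\cap A'=\mu\times\bM^F$. Since $\bM\neq\tG$, we have $m(K')<m(K)$. Let $\cD$ be the diagonal group, and put $\cD_0=(K\times K')\Delta\bM^F$. Then $\cD/\cD_0\cong A/\tilde K$.

The Deligne--Lusztig variety of a parabolic subgroup with Levi complement $\bM$ maps onto $\tilde G/K_0$. Let $\mathbf Y_1$ be the preimage of $I$, and put $X_0=H_c^d(\mathbf Y_1,k)c$, with $\mu$ acting by its natural character on both sides. This is a $k\cD_0$-module on which $\Delta C$ acts trivially. It induces to the Bonnaf\'e--Rouquier bimodule for $\tilde b$. So it is basic and indecomposable, and it induces a Morita equivalence between $kK\tilde b$ and $kK'c$.

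We claim that $X_0$ is $\cD$-stable. The cohomology of $\mathbf Y_1$ is induced from $(K_0\times(K_0\cap\bM))\Delta\bM^F$, so it is unchanged by the diagonal action of $\Lambda$. Hence an element of $\Delta A'$ carries $X_0$ to the module defined by another parabolic subgroup with Levi complement $\bM$. The two modules are isomorphic by~\cite[Theorem 7.2]{bdr}. That isomorphism is induced by maps of varieties commuting with conjugation by $\bM^F$, so it is an isomorphism of $k\cD_0$-modules. This proves the claim.

By Corollary~\ref{trichotomy}, $q$ is not a square. So $4\nmid|\Theta|$, and $4\nmid[\cD:\cD_0]$. If this index is odd, Lemma~\ref{glue} gives a model.

Suppose that it is even, and choose a $2$-element $\tau\in A'\setminus\tilde K$. Conjugating by $\Lambda$, we may assume that $\tau\in\tilde G\rtimes\Theta$. Its image in $\Theta$ does not come from the exceptional isogeny of $G_2$, since $\bM$ is neither a torus nor $\tG$. So $\tau\in\tilde G\gamma$, where $\gamma$ is a graph automorphism of order $2$ commuting with $F$. In particular $\bG$ has type $A$, $D$ or $E_6$. Hence $\bM$ has only classical components, and $\bM^*=C_{\tG^*}(s)$.

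Now $\tau$ acts on the torus $Z(\bM^*)$ with order at most $2$, and fixes $s$. Since $s$ has odd order, it lies in the connected fixed point group. No root of $\tG^*$ outside $\bM^*$ is therefore trivial on that subtorus. So there is a $\tau$-fixed character of $\bM$ that pairs nontrivially with every coroot outside $\bM$. It defines a $\tau$-stable parabolic subgroup with Levi complement $\bM$.

Use this parabolic subgroup to define $X_0$. Then $\tau$ acts on $\mathbf Y_1$, and $X_0$ extends to $\cD_1=\cD_0\langle(\tau,\tau)\rangle$. The extension is basic by Proposition~\ref{BR}, applied to $\bH=\tG\rtimes\langle\gamma\rangle$. Lemma~\ref{glue} now gives a model.
\end{proof}

\section{The other quasisimple groups}\label{others}

\begin{proposition}\label{allremovable}
Let $b$ be a solvable, non-nilpotent block of a quasisimple group $L$, faithful on $O_{2'}(Z(L))$. Then $L$ is as in \textup{(S2)}, or $b$ is removable.
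\end{proposition}

\begin{proof}
Assume that $L$ is not as in (S2). Put $\bar L=L/O_2(Z(L))$. The corresponding block $\bar b$ is solvable and not nilpotent. By Proposition~\ref{lieremovable} and the list of Schur multipliers in~\cite[6.1]{gls}, the following cases remain.

\emph{Lie type in characteristic $2$.} The block $\bar b$ has maximal defect. The unipotent radicals of the proper parabolic subgroups are self-centralising modulo $Z(\bar L)$. So a normal subgroup of the fusion system is normal in every proper parabolic subgroup containing a given Borel subgroup. This forces the twisted rank to be one, which gives a group from (S2). The Tits group is excluded by Goldschmidt's theorem, since its non-principal blocks have defect zero.

\emph{Ree groups ${}^2G_2(3^f)$.} Nontrivial semisimple elements of odd order are regular, so the non-principal blocks are nilpotent. By Okuyama's theorem (see~\cite{kmn}), the principal block is source algebra equivalent to that of $K'=\Aut(SL_2(8))$.

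By~(\ref{pic}), $\cT(B_0(kK'))$ has order $3$ and acts by tensoring with linear characters. A field automorphism fixes the trivial module, so it gives the identity of this group. Lemma~\ref{glue} yields a model with $A'=K'\times C_f$.

\emph{Alternating groups $\bar L=A_n$.} A block of $S_n$ of weight $w$ has the fusion system of $S_{2w}$, which is solvable only for $w\leq2$. By Lemma~\ref{updown}, $\bar b$ is covered by a block of weight $2$. That block has defect groups $D_8$, and Corollary~\ref{smallremovable}(ii) applies with $L.2=S_n$ or $2.S_n$.

\emph{Sporadic $\bar L$.} By Goldschmidt's theorem $\bar b$ is not principal. The non-principal blocks were determined by Landrock~\cite{la}. Apart from the nilpotent ones, they are as follows.
\begin{itemize}
\item Blocks with dihedral or semidihedral defect groups and three simple modules, in $He$, $Suz$, $O'N$, $Co_1$, $Fi_{24}'$, $HN$ and $M$. These are not solvable.
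\item A block of $Ly$ having a subpair in $2.A_{11}$ that comes from a block of weight $4$. It is not solvable.
\item A block of $Co_3$ with defect groups $(C_2)^3$. It is source algebra equivalent to $B_0(k\Aut(SL_2(8)))$ by~\cite{kmn}. As $\Out(Co_3)=1$, this gives a model.
\item Blocks with defect groups $C_2\times C_2$ or $D_8$ in $Ru$, $Fi_{23}$ and the Baby Monster. Corollary~\ref{smallremovable}(i) applies.
\item Blocks with defect groups $C_2\times C_2$ in $M_{12}$, $J_2$, $HS$ and $Fi_{24}'$. An outer automorphism fixes the block but interchanges two of its irreducible characters~\cite{atlas}. By~\cite[Proposition 2.1]{el} the defect groups in $\bar L.2$ are nonabelian, so they are $D_8$. Corollary~\ref{smallremovable}(ii) applies.
\end{itemize}

\emph{Exceptional triple covers.} Here $\bar L=3.S$, with $S$ equal to $A_6$, $A_7$ or a group in the following table. The second row lists a $2$-local subgroup from~\cite{atlas}.
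\[
\begin{array}{ccccc}
PSU_4(3)&\Omega_7(3)&G_2(3)&M_{22}&J_3\\
2^4.A_6&2^6.A_7&2^3.L_3(2)&2^4.A_6&2^{1+4}.A_5\\[6pt]
McL&Suz&O'N&Fi_{22}&Fi_{24}'\\
2^4.A_7&2^{1+6}.U_4(2)&4^3.L_3(2)&2^{10}.M_{22}&2^{11}.M_{24}
\end{array}
\]
In each case the normal $2$-subgroup is self-centralising in $S$, so it has a nonsolvable automiser in any block of maximal defect. For $3.A_6$, the two classes of self-centralising four groups show that such a block has the fusion system of $A_6$. So $\bar b$ does not have maximal defect, unless $S=A_7$.

A defect group of $\bar b$ is also a defect group of a block of the centraliser of an involution. For $S=A_6$, $PSU_4(3)$, $G_2(3)$, $M_{22}$ and $J_3$, these centralisers have a self-centralising normal $2$-subgroup in $S$, so no further block arises.

For the other groups in the table, further blocks arise only from blocks of defect zero of $A_8$, $L_3(4)$, $U_4(2)$, $U_4(3)$, $U_6(2)$ or their covers, and from non-principal blocks of $Fi_{22}$. Their defect groups are subgroups of $D_8$, as are those of $3.A_7$. In all these groups the outer automorphism inverts the centre of order $3$. Hence $\Out(L)_b=1$, and Corollary~\ref{smallremovable}(i) applies.
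\end{proof}

\section{Proof of the main theorem}\label{proof}

We first record the properties of standard blocks.

\begin{lemma}\label{standard}
Let $H$ be standard, with Sylow $2$-subgroup $P$. Put $Z=O_{2'}(H)$ and $R=P\cap F^*(H)$. Then $C_H(R)/Z$ is a $2$-group. Over each linear character of $Z$ there is exactly one block of maximal defect. It is solvable, with fusion system $\cF_P(H)$. The index $[H:Z]$ is bounded in terms of $|P|$.
\end{lemma}

\begin{proof}
The simple groups in (S2) have no nontrivial automorphism of odd order centralising a Sylow $2$-subgroup. So an element of odd order in $C_H(R)$ centralises $F^*(H)$, and lies in $Z$. This proves the first assertion, and the second follows from Brauer's first main theorem.

In each of these simple groups the Sylow $2$-normaliser is solvable and controls fusion. So $\cF_R(F^*(H))$ is solvable, and the block is solvable by Lemma~\ref{updown}. By the Frattini argument, the terms of the upper central series of $R$ are strongly closed in $\cF_P(H)$. Hence $R$ is normal in $\cF_P(H)$ by~\cite[I.4.6]{ako}. There is only one subpair on $R$ over the given character, so the fusion system of the block contains $\cF_P(N_H(R))=\cF_P(H)$.

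Finally, $|F^*(H)/Z|$ is bounded in terms of $|P|$. The generalised Fitting subgroup of $H/Z$ is $F^*(H)/Z$, so $|H/Z|$ is bounded too.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{main}.}
By Lemma~\ref{standard}, it remains to show that a solvable block $B$ is basic Morita equivalent to a standard block. Among the blocks basic Morita equivalent to $B$, choose a block $C$ of a group $H$ with $m(H)$ minimal. We may assume that $C$ is reduced, so that (S1) holds. Let $P$ be a defect group of $C$.

Let $L_1,\ldots,L_t$ be the components of $H$, and let $b_i$ be the block of $L_i$ under $C$. No $b_i$ is nilpotent, for otherwise $C$ would cover a nilpotent block of the product of the conjugates of $L_i$. In particular $P\cap L_i\not\leq Z(L_i)$.

Put $R=P\cap F^*(H)$ and $H_1=F^*(H)C_H(R)$. Then $H_1\lhd H$ by the Frattini argument. The group $C_H(R)$ centralises the Fitting subgroup and normalises each $L_i$. So $H_1/F^*(H)$ is solvable by Schreier's conjecture.

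Put $R_1=P\cap H_1$. Then $C_H(R_1)\leq H_1$, so a maximal subpair $(R_1,e)$ of the block of $H_1$ covered by $C$ is a $C$-subpair. By the Frattini argument again, $H/H_1$ is a quotient of $N_H(R_1,e)/C_H(R_1)$. This group is solvable, because $C$ is. So (S3) holds.

By Lemma~\ref{updown}, the block of $L_1\cdots L_t$ covered by $C$ is solvable, and hence so is each $b_i$. No $b_i$ is removable, by the minimality of $m(H)$. So Proposition~\ref{allremovable} gives (S2).

The non-nilpotent blocks of the groups in (S2) have maximal defect, so $R$ is a Sylow $2$-subgroup of $F^*(H)$. Since $C$ is quasiprimitive and $H/F^*(H)$ is solvable, $PF^*(H)/F^*(H)$ is a Sylow $2$-subgroup of $H/F^*(H)$ by~\cite[Lemma 2.2]{el}. Thus $C$ is a standard block. \hfill$\Box$

\medskip

\noindent\textbf{Proof of Corollary~\ref{hyp}.}
The system $O^2(\cF)$ is defined on the abelian group $Q$, so $B$ is solvable. As $\cF=\cF_P(H)$, we have $Q=P\cap O^2(H)$. The components $S_i$ of $H$ lie in $O^2(H)$, so they have abelian Sylow $2$-subgroups. Each is therefore $SL_2(2^n)$ or $J_1$.

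An automorphism of $S_i$ centralising a Sylow $2$-subgroup is inner. So $Q$ induces inner automorphisms on $F^*(O^2(H))$, and lies in that group. Take $Q_0=O_2(O^2(H))$. If $P$ is abelian, the same argument gives $P\leq F^*(H)$. \hfill$\Box$

\section{Derived equivalences and Rouquier's conjecture}\label{derived}

We prove Corollary~\ref{rouquier}. By~\cite{pz}, a basic Morita equivalence induces basic Morita equivalences between corresponding blocks of normalisers of subpairs. These lift to $\cO$ by~\cite{kl}. So we may assume that $B$ is a standard block of $H$, lying over a character $\lambda$ of $Z=O_{2'}(H)$.

Let $S=Q_0\times S_1\times\cdots\times S_t$ be as in Corollary~\ref{hyp}. Put $Q_i=Q\cap S_i$ and $N=N_H(Q)$, so that $H=SN$. Each $Q_i$ is an elementary abelian direct factor of $Q$, of rank at least two. In case (a) we therefore have $t=0$ and $N=H$, and there is nothing more to prove.

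For (b), let $A_i\leq\Aut(S_i)$ be the group induced by $N_N(S_i)$, and put $N_i=N_{S_i}(Q_i)$. The diagonal group of $S_iA_i$ and $A_i$ is $S_i\rtimes A_i$. We need a bounded complex $X_i$ of $\cO[S_i\rtimes A_i]$-modules whose restriction to $S_i\times N_i$ is a two-sided tilting complex for the principal blocks.

If $[A_i:N_i]$ is odd, such a complex is provided by Craven and Rouquier~\cite[Theorem 4.36]{cr}, in its form for overgroups of odd index. This rests on work of Okuyama and of Gollan and Okuyama. It covers the case $Q\leq Z(P)$. If $Q$ has no direct factor $(C_2)^4$, the only other possibility is $S_i=A_5$ and $A_i=S_4$.

In that case take Rickard's complex $\mathcal P\oplus\mathcal P'\to B_0(\cO A_5)$ from~\cite[Section 3]{ri}. The projective bimodules $\mathcal P$ and $\mathcal P'$ belong to the two simple modules of dimension two, and are interchanged by $S_4$. So their sum is induced from $A_5\times A_4$ to the diagonal group, and the differential extends by Frobenius reciprocity.

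Choose the $X_i$ compatibly with the conjugation action of $N$ on the components. With the usual sign rule for permuting factors,
\[
X=\cO Q_0\otimes X_1\otimes\cdots\otimes X_t
\]
is a complex for the diagonal group $S\rtimes N$ of $H$ and $N$, on which $\Delta Z$ acts trivially. Its restriction is a two-sided tilting complex for the principal blocks of $S$ and $N\cap S$.

Let $\hat X$ be the complex induced to $H\times N$, and let $e_0$ be the principal block idempotent of $S$. The natural maps from $\cO He_0$ and $\cO N$ to the derived endomorphism algebras of $\hat X$ are graded by $H/S$. They are quasi-isomorphisms on the identity components, and hence on all components. So $\hat Xe_\lambda$ induces a derived equivalence between $\cO He_0e_\lambda$ and $\cO Ne_\lambda$.

The group $R$ of Lemma~\ref{standard} is normal in $N$, and $C_N(R)/Z$ is a $2$-group. So $\cO Ne_\lambda$ is a single block, namely $b$. Hence $\cO He_0e_\lambda$ is also a single block, namely $B$. This proves Corollary~\ref{rouquier}.

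\end{document}
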